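\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{clm}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\gth}{\mathrm{girth}}
\newcommand{\eps}{\varepsilon}
\def\alabel{\upshape({\itshape \alph*\,})}

\begin{document}
\title{Girth and the fractional chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $g\ge 4$ there are graphs of girth $g$ and arbitrarily large fractional
chromatic number all of whose $C_g$-free subgraphs are $7$-colourable.
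This disproves the fractional Erd\H{o}s--Hajnal conjecture of Mohar and Wu, and it shows
that the original conjecture fails in host graphs of arbitrarily large girth.
The analogous statement about the independence ratio is true.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Proper colourings}

By a classical theorem of Erd\H{o}s~\cite{Erd59}, a graph without short cycles can have
arbitrarily large chromatic number. In the 1960s Erd\H{o}s and Hajnal~\cite{Erd69}
conjectured that such graphs occur everywhere: for all $g$ and $k$, every graph of
sufficiently large chromatic number should have a subgraph of girth at least~$g$ and
chromatic number at least $k$. Throughout this article subgraphs need not be induced,
and a graph is {\it $F$-free} if none of its subgraphs is isomorphic to $F$.

Short odd cycles can indeed be removed. R\"odl~\cite{Rodl} proved this for triangles, and
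the general case is due to Steiner~\cite{Steiner}.

\begin{thm}[Steiner]\label{thm:odd}
For all $g$ and $k$, every graph of sufficiently large chromatic number has a subgraph of
chromatic number at least $k$ without odd cycles of length at most~$g$. \qed
\end{thm}

Four-cycles behave differently. Kohlmeyer and Kruer recently refuted the conjecture by
finding triangle-free graphs of arbitrarily large chromatic number whose $C_4$-free
subgraphs are $6$-colourable. We refer to the account of Nguyen and Walczak~\cite{NW},
who lowered the number of colours to three.

These counterexamples are line digraphs, which makes them special in two respects.
They are unions of large complete bipartite graphs, so they say nothing about host graphs
that are already $C_4$-free. Furthermore, their fractional chromatic number is at
most~$4$, because the arcs leaving a random set of vertices form an independent set in the line digraph that
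contains each arc with probability $1/4$.

\subsection{Fractional colourings}

The {\it fractional chromatic number} $\chi_f(G)$ is the largest total weight that can be
distributed over the vertices of $G$, with nonnegative weights, so that no independent set
receives more than~$1$. Clearly $\chi_f(G)\le\chi(G)$. Mohar and Wu~\cite{MW} proposed the
following form of the Erd\H{o}s--Hajnal conjecture and proved it for $g=4$.

\begin{conj}[Mohar and Wu]\label{conj:MW}
For all $g$ and $k$, every graph of sufficiently large fractional chromatic number has a
subgraph of girth at least $g$ and fractional chromatic number at least $k$.
\end{conj}

Our main result disproves every remaining case. It does so even if the subgraph is only
required to have large ordinary chromatic number, and even if the host graph is assumed
to have large girth.

\begin{thm}\label{thm:main}
For every even $g\ge 4$ and every $k$ there is a graph $G$ with $\gth(G)\ge g$ and
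$\chi_f(G)\ge k$ all of whose $C_g$-free subgraphs are $7$-colourable. If $g$ is divisible
by~$4$, then six colours suffice.
\end{thm}

For $k>7$ the girth of such a graph is of course exactly $g$. Together with
Theorem~\ref{thm:odd} this determines by how much the girth can be raised in general.

\begin{cor}\label{cor:raise}
For integers $h>g\ge 3$ the following are equivalent.
\begin{enumerate}[label=\alabel]
\item\label{it:ra} For every $k$, every graph of girth at least $g$ and sufficiently large
chromatic number has a subgraph of girth at least $h$ and chromatic number at least $k$.
\item\label{it:rb} The number $g$ is odd and $h=g+1$.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:main} is a statement of Ramsey type. Indeed, if $k>7^r$, then $G$ is not
a union of $r$ graphs that are $7$-colourable, and so every $r$-colouring of its edges
yields a monochromatic~$C_g$. The girth Ramsey theorem of Reiher and R\"odl~\cite{RR}
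provides, for every graph~$F$ containing a cycle, Ramsey graphs with the same girth as $F$.
This suggests replacing $C_g$ by an arbitrary graph, which in view of
Theorem~\ref{thm:odd} has to be bipartite.

\begin{dfn}\label{dfn:width}
A nonempty bipartite graph $F$ without isolated vertices has {\it width at most $d$} if
it has a bipartition $(A,B)$ and a colouring of $A$ with $d$ colours in which any two
vertices with a common neighbour get different colours.
\end{dfn}

For instance, $K_{s,t}$ has width at most $\min\{s,t\}$. The width of an even cycle $C_g$
is at most $3$, and it is at most $2$ when $4$ divides $g$.

\begin{thm}\label{thm:F}
For every bipartite graph $F$ of width at most $d$ and every $k$ there is a graph $G$ with
$\gth(G)\ge\min\{\gth(F),8\}$ and $\chi_f(G)\ge k$ all of whose $F$-free subgraphs are
$(d+4)$-colourable.
\end{thm}

For general $F$ our argument does not remove the number $8$ from this statement, and we do
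not claim that the numbers of colours in the two theorems are optimal.

The weights witnessing $\chi_f(G)\ge k$ in our examples are extremely uneven. This cannot
be avoided, for Conjecture~\ref{conj:MW} becomes true when all vertices are given the same
weight. As usual, $\alpha(G)$ denotes the independence number.

\begin{thm}\label{thm:ratio}
Let $g\ge 3$ and $\delta\in(0,1)$. Every graph $G$ on $n\ge 1$ vertices with
$\alpha(G)\le(\delta/10)^{3g}n$ has a spanning subgraph $H$ with $\gth(H)>g$ and
$\alpha(H)<\delta n$.
\end{thm}

We end the introduction with some further earlier work and the origin of our tools.
Li~\cite{Li} confirmed the Erd\H{o}s--Hajnal conjecture for graphs whose number of edges is
polynomial in their chromatic number. Several other positive cases are surveyed
in~\cite{NW}, where the counterexample is also extended from $C_4$ to $K_{s,t}$, again
by means of line digraphs.

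Our way of forcing a general bipartite graph in Lemma~\ref{lem:HJ} is taken from the
{\it extension process}. This process goes back to Ne\v{s}et\v{r}il and R\"odl~\cite{NR} and was
developed by Reiher and R\"odl into one of the main mechanisms behind the girth Ramsey
theorem. We use its simplest form, with a density theorem in place of a colouring theorem.
The girth Ramsey theorem itself is not invoked.

Random graphs whose vertex classes have widely differing sizes were introduced by Pyber,
R\"odl, and Szemer\'edi~\cite{PRS}. Janzer, Steiner, and Sudakov~\cite{JSS} found a version
with large fractional chromatic number, and our Lemmata~\ref{lem:sparse}
and~\ref{lem:weight} adapt their calculations. The idea of treating separately those
vertices that keep many out-neighbours in a $C_4$-free subgraph comes from the work of
Kohlmeyer and Kruer. The new ingredient here is that these vertices can be made rare inside
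the random graph itself. This makes the passage to a line digraph unnecessary.

\subsection*{Organisation}
Section~\ref{sec:overview} explains the construction informally and is not needed later.
Section~\ref{sec:stars} provides the building blocks, and Section~\ref{sec:wagons} puts
them together. Theorems~\ref{thm:main} and~\ref{thm:F} are proved in
Section~\ref{sec:sub}. Section~\ref{sec:equal} contains the proof of
Theorem~\ref{thm:ratio} and can be read on its own.

\section{Overview}\label{sec:overview}

Consider a graph whose vertices lie on levels $V_1,\dots,V_K$ of rapidly increasing size,
where each vertex picks one random neighbour on every lower level. Give each level the
total weight $1$. An independent set that has collected much weight on the low levels
dominates almost all vertices above them, so the fractional chromatic number is large.

Now let the vertices of $V_j$ come in large groups, and let all members of a group pick the
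same neighbours. This does not affect the previous argument. In a $C_4$-free subgraph,
however, at most $\binom K2$ members of a group keep two or more of their downward edges.
Call these vertices exceptional. The other vertices induce a forest, and it remains to colour the
exceptional ones.

The order in which the group sizes are chosen is essential. We make the groups on level $j$
enormous in comparison with everything that happens on the levels above it. Then the
exceptional vertices of $V_j$ are so rare that hardly any higher group is adjacent to one of
them, no matter how they were selected. The groups adjacent to no lower exceptional
vertex need only one further colour. The remaining groups form a set that is tiny on every
level, and such sets turn out to span fewer than $3/2$ connections per group. So three more
colours finish the job.

To obtain host graphs of larger girth we must replace the complete bipartite graph between
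a group and its neighbours by something sparser. As in~\cite[Section~2]{RR}, we view a
bipartite graph $F$ as a union of stars and regard every star as an edge of an auxiliary
hypergraph. The stars are then extended so that they have one leaf for each lower level.
Finally we take a host for the auxiliary hypergraph and turn its edges back into stars.
Among any positive proportion of these stars that keep $d$ edges each, many keep the edges
leading to the same $d$ levels, and a density theorem finds a copy of $F$ among them.

Borrowing a term from~\cite{RR}, we call the resulting pieces {\it wagons}. As in that
work, the girth is controlled by looking separately at cycles inside a wagon and at cycles
of wagons.

\section{Star decompositions}\label{sec:stars}

\subsection{Forcing systems}

A {\it $t$-partite system} $X$ consists of disjoint finite sets $P_1(X),\dots,P_t(X)$,
whose elements are called {\it ports}, and a nonempty finite set $S(X)$ of {\it stars}.
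Every star $s$ has one port $s(j)\in P_j(X)$ for each $j\in[t]$. Distinct stars may have the
same ports. The {\it incidence graph} $I(X)$ is the bipartite graph in which each star is
joined to its $t$ ports, and the edge between $s$ and $s(j)$ is said to have
{\it position}~$j$.

\begin{dfn}\label{dfn:forcing}
A $t$-partite system $X$ is {\it $(F,d,\eps)$-forcing} if in every $F$-free subgraph of
$I(X)$ at most $\eps|S(X)|$ stars have degree at least $d$.
\end{dfn}

If $t<d$, then a single star has this property, and its incidence graph is acyclic. For
$t\ge d$ we shall use the following consequence of the pigeonhole principle.

\begin{fact}\label{fact:box}
Suppose that more than $\eps|S(X)|$ stars have degree at least $d$ in a subgraph $\Gamma$
of $I(X)$. Then there is a set $J\subseteq[t]$ of size $d$ such that for more than
$2^{-t}\eps|S(X)|$ stars all their edges with positions in $J$ belong to $\Gamma$. \qed
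\end{fact}

\subsection{Hales--Jewett powers}

A {\it combinatorial line} in $S^n$ is obtained by fixing the entries outside a nonempty
set $M\subseteq[n]$ and letting the entries in $M$ run through $S$ simultaneously. We need the densityHales--Jewett theorem~\cite{FK}.

\begin{thm}[Furstenberg and Katznelson]\label{thm:DHJ}
For every nonempty finite set $S$ and every $\gamma>0$ there is an $n$ such that each subset
of $S^n$ of size at least $\gamma|S|^n$ contains a combinatorial line. \qed
\end{thm}

The host in the next lemma is the Hales--Jewett construction of~\cite[\S3.1]{RR}; see
also~\cite{NR}.

\begin{lemma}\label{lem:HJ}
If $F$ has width at most $d$, then for all $t\ge 1$ and $\eps>0$ there is an
$(F,d,\eps)$-forcing $t$-partite system $X$ with $\gth(I(X))\ge\min\{\gth(F),8\}$.
\end{lemma}

\begin{proof}
We may assume $t\ge d$. Take a bipartition $(A,B)$ and a colouring of $A$ as in
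Definition~\ref{dfn:width}. For every $d$-element set $J\subseteq[t]$ we identify the colours
with the members of $J$ and define a $t$-partite system $Y_J$ whose set of stars is $B$.
If $b\in B$ has a neighbour of colour $j$, then this neighbour is $b(j)$. Otherwise $b(j)$
is a new port used by no other star. So $I(Y_J)$ arises from $F$ by attaching leaves, and
all edges of $F$ have their positions in $J$. Let $Y$ be the disjoint union of the systems
$Y_J$, and note that $\gth(I(Y))=\gth(F)$.

Let $n$ be given by Theorem~\ref{thm:DHJ} for $S=S(Y)$ and $\gamma=2^{-t}\eps$. Define $X$ by
\[
 P_j(X)=P_j(Y)^n,\qquad S(X)=S(Y)^n,\qquad (s_1,\dots,s_n)(j)=(s_1(j),\dots,s_n(j))\,.
\]

Suppose that more than $\eps|S(X)|$ stars have degree at least $d$ in
$\Gamma\subseteq I(X)$. By Fact~\ref{fact:box} and the choice of $n$ there are a set $J$ and a
combinatorial line such that $\Gamma$ contains all edges with positions in $J$ at the stars
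of this line. Let $M$ be the set of its varying coordinates and let $c_\nu$, for
$\nu\notin M$, be its fixed entries. Send a star $s$ of $Y$ to the tuple with entry $s$ on
$M$ and entries $c_\nu$ elsewhere. Send a port $y\in P_j(Y)$ to the tuple with entry $y$ on
$M$ and entries $c_\nu(j)$ elsewhere. This embeds $I(Y)$ into $I(X)$ and preserves
positions. Hence it maps the copy of $F$ in $I(Y_J)$ into $\Gamma$, and $X$ is
$(F,d,\eps)$-forcing.

As $I(X)$ is bipartite, it remains to discuss cycles of lengths four and six. A four-cycle
in $I(X)$ consists of two distinct stars that agree in two positions. In a coordinate where
these stars differ we see a four-cycle of $I(Y)$.

Now suppose that $\gth(I(Y))\ge 8$ and that $I(X)$ has a six-cycle with stars $s,s',s''$.
Any two of its three ports belong to a common star, so they lie in three different sets
$P_j(X)$. Choose $\nu$ with $s_\nu\ne s'_\nu$. If $s''_\nu$ were equal to $s_\nu$ or to
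$s'_\nu$, then $s_\nu$ and $s'_\nu$ would agree in two positions, which is impossible. Thus
the $\nu$-th coordinates of our six vertices are distinct and form a six-cycle in $I(Y)$,
a contradiction.
\end{proof}

\subsection{Cycles}

When $F$ is a cycle, a random host does better. The {\it loose $\ell$-cycle} of uniformity
$d$ is obtained from $C_\ell$ by enlarging each edge with $d-2$ new vertices. The following
is a special case of the Tur\'an theorem for random hypergraphs, proved by
Schacht~\cite{Schacht} and by Conlon and Gowers~\cite{CG}. The case $d=2$ is due to Haxell,
Kohayakawa, and \L uczak~\cite{HKL}.

\begin{thm}\label{thm:turan}
Let either $d=2$ and $\ell\ge 4$ be even, or $d=3$ and $\ell\ge 3$. For every $\gamma>0$
there is a constant $C_0$ with the following property. If
$p\ge C_0N^{1+1/(\ell-1)-d}$, then with probability $1-o(1)$ any $\gamma pN^d$ or more edges of the
binomial random hypergraph $G^{(d)}(N,p)$ contain a loose $\ell$-cycle. \qed
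\end{thm}

To match this with the general theorem, observe that these loose cycles are $d$-partite and
therefore have Tur\'an density zero. Moreover, the largest value of $(e-1)/(v-d)$ over their
subhypergraphs with $e\ge 2$ edges and $v$ vertices is $(\ell-1)/((d-1)\ell-d)$.

\begin{lemma}\label{lem:cycle}
Let $g\ge 4$ be even. Put $d=2$ if $4$ divides $g$, and $d=3$ otherwise. For all $t\ge 1$
and $\eps>0$ there is a $(C_g,d,\eps)$-forcing $t$-partite system $X$ with
$\gth(I(X))\ge g$.
\end{lemma}

\begin{proof}
The case $g=4$ is covered by Lemma~\ref{lem:HJ}. So we may assume $\ell=g/2\ge 3$ and
$t\ge d$. Let $C_0$ be given by Theorem~\ref{thm:turan} for $\gamma=2^{-t-2}d^{-d}\eps$. Let
$n$ tend to infinity and put $\mu=2C_0n^{1+1/(\ell-1)}$.

Take $t$ disjoint sets of $n$ ports each, and make each of their $n^t$ transversals a star
independently with probability $\mu/n^t$. For $2\le i<\ell$ the expected number of cycles of
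length $2i$ in the incidence graph is at most
\[
 (tn)^i(\mu/n^2)^i=O(n^{i/(\ell-1)})=o(\mu)\,.
\]
We delete one star from each of these cycles and call the result $X$. Then
$\gth(I(X))\ge g$, and $|S(X)|\ge\mu/2$ holds with probability $1-o(1)$.

For a $d$-element set $J\subseteq[t]$, restrict all the original random stars to the
positions in~$J$. This gives a $d$-partite hypergraph $X_J$ in which the transversals appear
independently with a probability $p=(1+o(1))\mu/n^d$. We can regard $X_J$ as a
subhypergraph of $G^{(d)}(dn,p)$, and $p$ is large enough for Theorem~\ref{thm:turan}.
Since $\gamma p(dn)^d\le 2^{-t-1}\eps\mu$, with probability $1-o(1)$ the following holds
for all $J$: any $2^{-t-1}\eps\mu$ or more edges of $X_J$ contain a loose $\ell$-cycle.

Fix an outcome with these properties and suppose that more than $\eps|S(X)|$ stars have
degree at least $d$ in $\Gamma\subseteq I(X)$. Fact~\ref{fact:box} yields a set $J$ and more
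than $2^{-t-1}\eps\mu$ stars whose edges with positions in $J$ belong to $\Gamma$. Their
restrictions to $J$ are distinct, because $I(X)$ has no four-cycle. Hence these restrictions
contain a loose $\ell$-cycle, and this gives a cycle of length $g$ in $\Gamma$.
\end{proof}

\subsection{Orientation}

By the last two lemmata, Theorems~\ref{thm:main} and~\ref{thm:F} are reduced to the
following statement, which is proved in the next two sections.

\begin{prop}\label{prop:main}
Let $F$ be a nonempty graph without isolated vertices, and let $d\ge 1$ and $g\ge 3$.
Suppose that for all $t\ge 1$ and $\eps>0$ there is an $(F,d,\eps)$-forcing $t$-partite
system whose incidence graph has girth at least $g$. Then for every $k$ there is a graph
$G$ with $\gth(G)\ge g$ and $\chi_f(G)\ge k$ all of whose $F$-free subgraphs are
$(d+4)$-colourable.
\end{prop}

We shall need no information about the sizes of the forcing systems or the degrees of
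their ports.

\section{Assembling wagons}\label{sec:wagons}

\subsection{The construction}

Let $F$, $d$, $g$, and $k$ be as in Proposition~\ref{prop:main}. Fix an integer $K\ge 2$ with
\begin{equation}\label{eq:K}
 K-1\ge k(\ln K+3)\,.
\end{equation}
We choose
\begin{equation}\label{eq:order}
 \eps_K,\ X_K,\ \sigma_K,\ \beta_K,\quad
 \eps_{K-1},\ X_{K-1},\ \sigma_{K-1},\ \beta_{K-1},\quad\dots,\quad
 \eps_2,\ X_2,\ \sigma_2,\ \beta_2
\end{equation}
from left to right. Each of $\eps_j$, $\sigma_j$, $\beta_j$ is a positive real number that is
sufficiently small in terms of $K$ and all earlier choices. The precise requirements appear
in~\S\ref{subsec:links}, and we also ensure $\beta_2\le\dots\le\beta_K$. The system $X_j$ is
$(j-1)$-partite and $(F,d,\eps_j)$-forcing, and it satisfies $\gth(I(X_j))\ge g$. In
addition, let $X_1$ consist of one star and no ports.

All these objects are kept fixed while an integer $N$ tends to infinity. Put $m_1=N$ and
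define recursively
\[
 n_j=m_j|S(X_j)|\qquad\text{and}\qquad m_{j+1}=K^2(n_1+\dots+n_j)\,.
\]
For every $j\in[K]$ we take $m_j$ copies of $X_j$, called the {\it wagons of level $j$}.
All wagons are mutually disjoint. Let $V_j$ be the set of the $n_j$ stars in the wagons of
level $j$.

If $W$ is a wagon of level $j$ and $h<j$, then we say that the ports in $P_h(W)$
{\it aim at~$V_h$}. Independently for every port we choose a uniformly random {\it target}
in the set it aims at. Let $G_0$ be the graph on $V_1\cup\dots\cup V_K$ in which every star
is joined to the targets of its ports. So the sets $V_j$ are independent, and each vertex
has exactly one neighbour on every lower level.

We also define a multigraph $\Lambda$ whose vertices are the wagons. Every port contributes
one edge to $\Lambda$, called its {\it link}. The link {\it starts} at the wagon of the port
and {\it ends} at the wagon containing the target. Links always lead to a lower level, so
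there are no loops. Two parallel links count as a cycle of length two.

We have $m_1\le n_1\le m_2\le n_2\le\cdots$ and $n_1+\dots+n_j\le 2n_j$, whence
$m_{j+1}\le 2K^2n_j$. This has the following consequences.

\begin{fact}\label{fact:size}
\begin{enumerate}[label=\alabel]
\item\label{it:sa} At most $Bn_j$ ports aim at $V_j$, where $B$ depends only on $K$ and
$X_{j+1},\dots,X_K$.
\item\label{it:sb} There are at most $B'm_j$ wagons of level at least $j$, and each has at
most $B'$ ports, where $B'$ depends only on $K$ and $X_j,\dots,X_K$. \qed
\end{enumerate}
\end{fact}

\subsection{Links}\label{subsec:links}

We show first that a small set cannot be hit by many ports.

\begin{lemma}\label{lem:hit}
With probability $1-o(1)$ the following holds for all $j\in[2,K]$ and $U\subseteq V_j$.
\begin{enumerate}[label=\alabel]
\item\label{it:ha} If $j<K$ and $|U|\le\eps_jn_j$, then at most $\beta_{j+1}n_j$ ports have
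their targets in $U$.
\item\label{it:hb} If $|U|\le\beta_jn_j$, then at most $\sigma_jm_j/(4K)$ ports have their
targets in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $B$ from Fact~\ref{fact:size}\ref{it:sa} and let $a,b\in(0,1)$. We sum over all subsets
of $V_j$ and all sets of ports aiming at $V_j$. The probability that some set of at most
$an_j$ vertices contains the targets of $bn_j$ or more ports is thus at most
\[
 2^{n_j}\,2^{Bn_j}\,a^{bn_j}\,.
\]
This is $o(1)$ provided that $a$ is sufficiently small in terms of $B$ and $b$.
For~\ref{it:ha} we take $a=\eps_j$ and $b=\beta_{j+1}$. For~\ref{it:hb} we take $a=\beta_j$
and $b=\sigma_j/(4K|S(X_j)|)$. In both cases $a$ is chosen in~\eqref{eq:order} after $B$ and
$b$ have been determined.
\end{proof}

Next, small sets of wagons are sparse. What counts as small depends on the lowest level
that is allowed.

\begin{lemma}\label{lem:sparse}
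With probability $1-o(1)$ the following holds for all $j\in[2,K]$. Every set $Y$ of at most
$\sigma_jm_j$ wagons of level at least $j$ spans at most $5|Y|/4$ links.
\end{lemma}

\begin{proof}
Take $B'$ from Fact~\ref{fact:size}\ref{it:sb}. A set $Y$ of $y$ wagons of level at least $j$
has at most $B'y$ ports. The link of a port aiming at $V_h$ cannot end in $Y$ if $h<j$.
If $h\ge j$, it does so with probability at most $y/m_h\le y/m_j$. So the probability that
there is a counterexample of size~$y$ is at most
\[
 \Bigl(\frac{eB'm_j}{y}\Bigr)^{y}\,2^{B'y}\Bigl(\frac{y}{m_j}\Bigr)^{5y/4}
 =\Bigl(eB'2^{B'}\bigl(y/m_j\bigr)^{1/4}\Bigr)^y\,.
\]
We may assume $eB'2^{B'}\sigma_j^{1/4}\le 1/2$. Then for $1\le y\le\sigma_jm_j$ the right side
is at most $2^{-y}$, and for every fixed $y$ it tends to zero. Hence the sum over $y$ is
$o(1)$.
\end{proof}

Call a wagon {\it defective} if it lies on a cycle of length at most $2g$ in $\Lambda$.

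\begin{lemma}\label{lem:defect}
With probability $1-o(1)$ there are at most $N$ defective wagons.
\end{lemma}

\begin{proof}
There are $O(N)$ wagons, each having $O(1)$ ports, and a given link ends at a given wagon
with probability at most $1/N$. So for every fixed $y$ the expected number of cycles of length $y$
in $\Lambda$ is $O(1)$. Now apply Markov's inequality.
\end{proof}

\subsection{Independent sets}

Give each vertex of $V_j$ the weight $1/n_j$.

\begin{lemma}\label{lem:weight}
With probability $1-o(1)$ every independent set in $G_0$ has weight at most $\ln K+3$.
\end{lemma}

\begin{proof}
Fix $j\ge 2$ and a set $T\subseteq V_1\cup\dots\cup V_{j-1}$, and write $p_h=|T\cap V_h|/n_h$.
A given star in $V_j$ has no neighbour in $T$ with probability $\prod_{h<j}(1-p_h)$. The
proportion of such stars in $V_j$ is the average of the corresponding proportions in the
$m_j$ wagons of level $j$. These are independent random variables with values in $[0,1]$. By
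Hoeffding's inequality their average exceeds
\begin{equation}\label{eq:free}
 \exp(-p_1-\dots-p_{j-1})+1/K
\end{equation}
with probability at most $\exp(-2m_j/K^2)=\exp(-2(n_1+\dots+n_{j-1}))$. There are
$2^{n_1+\dots+n_{j-1}}$ choices for $T$, so with probability $1-o(1)$ this happens for no $j$
and no $T$.

In this case let $T$ be an independent set in $G_0$ and again write $p_h=|T\cap V_h|/n_h$.
Each $p_j$ with $j\ge2$ is bounded by~\eqref{eq:free}. If the partial sums of
$p_1+\dots+p_K$ reach $\ln K$ at all, then the first one to do so is at most $\ln K+1$, and
every later term is at most $2/K$.
\end{proof}

From now on we fix a large $N$ and an outcome satisfying the conclusions of
Lemmata~\ref{lem:hit}\,--\,\ref{lem:weight}. Let $G$ be obtained from $G_0$ by deleting the
stars of all defective wagons. The total weight of $G_0$ is $K$, and each wagon has weight at most
$1/N$. So $G$ has weight at least $K-1$, and by~\eqref{eq:K} we obtain
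\begin{equation}\label{eq:chif}
 \chi_f(G)\ge\frac{K-1}{\ln K+3}\ge k\,.
\end{equation}

\subsection{Girth}

\begin{lemma}\label{lem:girth}
We have $\gth(G)\ge g$.
\end{lemma}

\begin{proof}
Let $\widehat G$ be the disjoint union of the incidence graphs of the non-defective wagons,
modified as follows. Every port whose target lies in $V(G)$ is joined to its target by a new
edge, and all other ports are deleted. The new edges correspond to distinct links between
non-defective wagons. Contracting them yields $G$.

Suppose that $G$ has a cycle of length $\ell<g$. By inserting at most two new edges at each
of its vertices we lift it to a cycle in $\widehat G$ with $\ell$ old edges and at most
$2\ell$ new ones. If there are no new edges, this cycle lies in one wagon, contrary to
$\gth(I(X_j))\ge g$. Otherwise the new edges give a nonempty closed trail of length at most
$2\ell$ in $\Lambda$. This trail contains a cycle, although none of its wagons is defective.
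This is again a contradiction.
\end{proof}

\section{Subgraphs without $F$}\label{sec:sub}

Throughout this section $\Gamma$ is an $F$-free subgraph of $G$. As $F$ has no isolated
vertices, we may assume that $\Gamma$ is spanning.

\subsection{Exceptional vertices}

A vertex is {\it exceptional} if it has at least $d$ neighbours in $\Gamma$ on lower levels,
and {\it ordinary} otherwise. All vertices of level $1$ are ordinary.

\begin{lemma}\label{lem:rare}
For $j\in[2,K]$ there are at most $\eps_jn_j$ exceptional vertices in $V_j$.
\end{lemma}

\begin{proof}
Let $W$ be a non-defective wagon of level $j$. No two of its links are parallel, so its ports
have distinct targets. Sending every port to its target therefore embeds $I(W)$ into $G_0$.
The edges mapped into $\Gamma$ form an $F$-free subgraph of $I(W)$, in which the exceptional
stars of $W$ have degree at least $d$. By Definition~\ref{dfn:forcing} there are at most
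$\eps_j|S(X_j)|$ such stars. It remains to sum over $W$.
\end{proof}

We call a wagon {\it busy} if one of its ports has an exceptional target. Wagons of level~$1$
have no ports and are never busy.

\begin{lemma}\label{lem:busy}
The submultigraph of $\Lambda$ induced by the busy wagons is $3$-colourable.
\end{lemma}

\begin{proof}
The key point is that the number of busy wagons on level $j$ is controlled by constants
that were chosen after $X_j$ and $\sigma_j$.

\begin{clm}\label{clm:end}
For $j\in[2,K]$ at most $\sigma_jm_j/(4K)$ links end at busy wagons of level $j$.
\end{clm}

\begin{proof}
Let $2\le h<j$. By Lemma~\ref{lem:rare} and Lemma~\ref{lem:hit}\ref{it:ha}, at most
$\beta_{h+1}n_h\le\beta_jn_h$ ports have an exceptional target in $V_h$. Consequently the
number of busy wagons of level $j$ is at most
\[
 \beta_j(n_1+\dots+n_{j-1})\le\beta_jm_j\,.
\]
Together they contain at most $\beta_jn_j$ stars, and the claim follows from
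Lemma~\ref{lem:hit}\ref{it:hb}.
\end{proof}

Now consider any nonempty set $Y$ of busy wagons. Let $j\in[2,K]$ be minimal with
$|Y|\le\sigma_jm_j$, and put $j=K+1$ if there is no such index.

A link that ends on a level at least $j$ also starts on such a level. So by
Lemma~\ref{lem:sparse} the set $Y$ spans at most $5|Y|/4$ links of this kind. For every
$h\in[2,j-1]$, Claim~\ref{clm:end} and the minimality of $j$ show that at most
\[
 \frac{\sigma_hm_h}{4K}<\frac{|Y|}{4K}
\]
links spanned by $Y$ end on level $h$. Altogether $Y$ spans fewer than $3|Y|/2$ links, and
thus some wagon in $Y$ is incident with at most two of them. As $Y$ was arbitrary, the busy
wagons can be coloured greedily with three colours.
\end{proof}

\subsection{The final colouring}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By~\eqref{eq:chif} and Lemma~\ref{lem:girth} it only remains to show $\chi(\Gamma)\le d+4$.

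We colour the ordinary vertices level by level, starting with $V_1$. Each of them has at most
$d-1$ neighbours that were coloured before it, so $d$ colours suffice.

For the exceptional vertices we use four new colours. Those in busy wagons receive the colour
that Lemma~\ref{lem:busy} assigns to their wagon, and all others receive the fourth colour.
Suppose that $uv$ is an edge between exceptional vertices, where $u$ is on the higher level.
Then $v$ is the target of a port of $u$, so the wagon of $u$ is busy and linked to the wagon
of $v$. If the latter is also busy, then $u$ and $v$ have different colours by
Lemma~\ref{lem:busy}. If it is not, then $v$ has the fourth colour and $u$ does not.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:F}]
Combine Proposition~\ref{prop:main} with Lemma~\ref{lem:cycle} and Lemma~\ref{lem:HJ},
respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:raise}]
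Theorem~\ref{thm:odd} shows that~\ref{it:rb} implies~\ref{it:ra}. If~\ref{it:rb} fails, then
there is an even number $g'$ with $g\le g'<h$. The graphs that Theorem~\ref{thm:main} provides
for $g'$ have girth at least $g$ and arbitrarily large chromatic number. Their subgraphs of
girth at least $h$ are $C_{g'}$-free and hence $7$-colourable.
\end{proof}

\section{Equal weights}\label{sec:equal}

We prove Theorem~\ref{thm:ratio} by the deletion method of~\cite{Erd59}, applied to a random
subgraph of~$G$. The edges are kept with different probabilities, which come from a
minimisation problem.

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Put $A=32/\delta$, $L=8gA^g$, and $\eta=(\delta/2)^g$. Since $32g\le 7^g$, we have
\begin{equation}\label{eq:const}
 \frac{\eta^2}{4L}=\frac{\delta^{3g}}{32g\cdot 128^g}>\Bigl(\frac{\delta}{10}\Bigr)^{3g}\,.
\end{equation}
Moreover, $\alpha(G)\ge 1$ implies $n\ge 1000$.

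Let $\mathcal T$ be the family of all sets of $\lceil\delta n/2\rceil$ vertices. Given a
probability distribution on $\mathcal T$ and an edge $e$, let $q_e$ be the probability that
the random set contains both ends of $e$. By compactness there is a distribution minimising
\[
 Q=\sum_{e\in E(G)}q_e^g\,.
\]
If we move this distribution towards the point mass at some $T\in\mathcal T$, the derivative
of $Q$ is nonnegative. This means that
\begin{equation}\label{eq:opt}
 \sum_{e\in E(G[T])}q_e^{g-1}\ge Q\qquad\text{for every }T\in\mathcal T\,.
\end{equation}

\begin{clm}
We have $Q>Ln$.
\end{clm}

\begin{proof}
Assume $Q\le Ln$ and intersect $g$ independent samples from our distribution. By convexity
the expected size of the intersection is at least $\eta n$, and the expected number of edges
it spans is $Q$. Keep each of its vertices independently with probability $\pi=\eta/(2L)$,
and then delete one end of every remaining edge. This yields
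\[
 \alpha(G)\ge\pi\eta n-\pi^2Ln=\frac{\eta^2n}{4L}\,,
\]
which by~\eqref{eq:const} contradicts our assumption on $G$.
\end{proof}

Set $\lambda=8n/Q$, so that $\lambda<1/(gA^g)$. Form a random spanning subgraph $R$ of $G$
by keeping every edge $e$ independently with probability $p_e=\lambda q_e^{g-1}$.
By~\eqref{eq:opt}, each $T\in\mathcal T$ spans at least $8n$ edges of $R$ in expectation.
Chernoff's inequality shows that it spans fewer than $4n$ edges with probability at most
$\exp(-n)$. As $|\mathcal T|\le 2^n$, with probability greater than $1/2$
\begin{equation}\label{eq:span}
 \text{every }T\in\mathcal T\text{ spans at least }4n\text{ edges of }R\,.
\end{equation}

Call a vertex $v$ {\it heavy} if $\sum_{e\ni v}p_eq_e>A$, and {\it light} otherwise. Because
$\sum_ep_eq_e=\lambda Q=8n$, there are at most $16n/A=\delta n/2$ heavy vertices.

Consider a cycle of length $\ell\le g$ in $G$ whose vertices are light. List its edges in
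cyclic order as $e_0,e_1,\dots,e_{\ell-1}$, where $q_{e_0}$ is smallest. Then
$p_{e_0}\le\lambda q_{e_1}\cdots q_{e_{\ell-1}}$, so the cycle belongs to $R$ with
probability at most
\[
 \lambda\prod_{i=1}^{\ell-1}p_{e_i}q_{e_i}\,.
\]
The path $e_1,\dots,e_{\ell-1}$ determines the cycle. Summing over all such paths one edge at
a time, we see that the expected number of cycles of length at most $g$ in $R$ on light
vertices is at most $\sum_{\ell=3}^g\lambda nA^{\ell-1}\le n$. By Markov's inequality there is
an outcome $R$ that satisfies~\eqref{eq:span} and has at most $2n$ of these cycles.

Delete from $R$ one edge of each of these cycles, as well as all edges at heavy vertices. The
resulting spanning subgraph $H$ has girth greater than $g$. A set $T\in\mathcal T$ of light
vertices still spans at least $2n$ edges. So every independent set in $H$ has fewer than
$\delta n/2$ light vertices and at most $\delta n/2$ heavy ones, which proves
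$\alpha(H)<\delta n$.
\end{proof}

\end{document}
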